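# Closed mean curvature flows realize all self-shrinkers with conical and cylindrical ends

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that every nonflat embedded self-shrinking hypersurface with finitely many ends, each conical or cylindrical, is the tangent flow of a closed embedded mean curvature flow at its first singular time. Consequently, the first-time singularity models of closed embedded surfaces in $\mathbb R^3$ are exactly the nonflat properly embedded shrinkers of finite topology. For asymptotically conical shrinkers we allow any codimension and prescribe any decaying eigenmode as the leading term. Finally, every shrinking hypersurface of bounded curvature, with no assumption on its ends, is a tangent flow of a Brakke flow with smooth closed initial data.

## 1. Introduction

A *shrinker* is a smooth, connected, properly embedded submanifold $\Sigma^n\subset\mathbb R^N$, $n\ge2$, with $\mathbf H+x^\perp/2=0$. For a flow $M_t$, $t_0\le t<0$, put $\tau=-\log(-t)$ and $\tilde M_\tau=e^{\tau/2}M_t$. The flow *realizes* $\Sigma$ if $\tilde M_\tau\to\Sigma$ locally smoothly with multiplicity one as $\tau\to\infty$. Then $\Sigma_t=\sqrt{-t}\,\Sigma$ is its unique backward tangent flow at $(0,0)$.

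An end $E$ is *conical* if, as $\rho\to\infty$, $\rho^{-1}E$ converges in $C^\infty_{loc}(\mathbb R^N\setminus0)$ with multiplicity one to the cone over a closed embedded submanifold of the sphere. If $\rho^{-1}\Sigma$ converges in this way, $\Sigma$ is *asymptotically conical*.

For $N=n+1$, an end is *cylindrical* if it stays within bounded distance of a ray $\mathbb R_+v$, $|v|=1$, and $E-\rho v\to\Gamma\times\mathbb Rv$ locally smoothly with multiplicity one. Here $\Gamma$ may be any closed connected embedded shrinking hypersurface of $v^\perp$.

The linearized operator on normal fields is
$$L=\mathcal L+\tfrac12+\langle\,\cdot\,,A_{ij}\rangle A^{ij},\qquad \mathcal L=\Delta-\tfrac12\nabla_{x^T}.$$
It is self-adjoint for the norm $\|f\|^2=\int_\Sigma|f|^2e^{-|x|^2/4}$, and eigenfields are taken in this $L^2$ space.

### Previous results

Lee and Zhao [LZ] realized every asymptotically conical shrinking hypersurface by a closed embedded flow with a type I singularity.

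The best result I know is due to Chen, Lee, Sun and Zhao [CLSZ]. They realize, at the first singular time, the shrinking hypersurfaces that are closed, asymptotically conical, or a product of one of these with $\mathbb R^k$. In the first two cases they also treat forced flows and prescribe a leading term $e^{-\lambda\tau}\psi$, where $L\psi=-\lambda\psi$ and $0<\lambda<\frac12$.

### New results

**Theorem A.** Let $\Sigma^n\subset\mathbb R^{n+1}$ be a nonflat shrinker with finitely many ends, each conical or cylindrical. Then $\Sigma$ is realized at the first singular time by a smooth mean curvature flow of closed embedded hypersurfaces.

**Corollary B.** The tangent flows of closed embedded surfaces in $\mathbb R^3$ at singular points of the first singular time are exactly the multiplicity-one flows $\sqrt{-t}\,\Sigma$, where $\Sigma$ is a nonflat shrinker of finite topology.

**Theorem C.** Let $\Sigma^n\subset\mathbb R^N$ be a nonflat shrinker of any codimension that is closed or asymptotically conical. Let $L\psi=-\lambda\psi$ with any $\lambda>0$, and let $\kappa<2\lambda$. Then $\Sigma$ is realized by a smooth flow of closed embedded submanifolds whose only singular point at time $0$ is the origin. The singularity is of type I, and on each compact set $\tilde M_\tau$ is eventually the normal graph of
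$$u=e^{-\lambda\tau}\psi+O(e^{-\kappa\tau})\quad\text{in }C^2.\tag{1}$$

**Theorem D.** Let $\Sigma^n\subset\mathbb R^{n+1}$ be any shrinker with bounded second fundamental form, and let $\psi,\lambda,\kappa$ be as in Theorem C. Then $\Sigma$ is realized, with asymptotics (1), by a unit-regular integral Brakke flow starting from a smooth closed embedded hypersurface.

Corollary B settles the realization problem in $\mathbb R^3$. Previously it was available only conditionally on Ilmanen's conjecture [I3] that the round cylinder is the only shrinker in $\mathbb R^3$ with a cylindrical end. To my knowledge that conjecture is open, and no non-product shrinking hypersurface with a cylindrical end is known. Theorem A makes realization independent of this question in all dimensions.

Theorem C goes beyond [CLSZ] for known shrinkers, since it allows $\lambda\ge\frac12$ and higher codimension. For instance, it applies to the Lee–Wang Möbius band $\{(\cosh s\,e^{2i\alpha},\sqrt2\sinh s\,e^{-i\alpha})\}\subset\mathbb C^2$ of [LW].

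In Theorem D, I do not claim that $0$ is the first singular time. The first-time results of [CLSZ] for general products, and their results on forced flows, are not reproved here.

### Method

We use a topological shooting argument, as in [AV, St, LZ, CLSZ]. We localize it to a ball of rescaled radius $e^{\gamma\tau}$ with $\gamma<\frac12$, so that the ends play no role. Extending a graphical region by pseudolocality and then improving the estimates is an idea from [CIM]; see also [BL].

The main difficulty is to keep a cylindrical end, which may be unstable, from becoming singular too early. We show that every high spectral window contains an eigenfunction with a fixed sign far out on that end. Prescribing such a rapidly decaying mode makes the end a radial graph while the perturbation is still small. The rest of the end is then controlled by the Jacobi field $\langle x,\nu\rangle+2tH$, familiar from [Sm, CCMS].

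## 2. Preliminaries

Let $\Sigma$ be a shrinker with bounded $A$. Then $x^\perp=-2\mathbf H$ is bounded, and so is each $\nabla^kA$, by interior estimates for $\Sigma_t$. The area ratios of $\Sigma$ are bounded, by [DX] and the monotonicity formula [Hu]. Write
$$K=\sup|A|^2+1,\qquad\langle x\rangle=(1+|x|^2)^{1/2},$$
and let $[u](x)$ be the $C^{2,1/2}$ norm of $u$ on the intrinsic unit ball about $x$.

### Graphs

The graph of a $C^1$-small normal field $u$ moves by the rescaled flow if and only if
$$\partial_\tau u=Lu+Q(u),\qquad Q(u)=(a^{ij}-g^{ij})\nabla_i\nabla_ju+Q_0(x,u,\nabla u).\tag{2}$$
Here $a^{ij}(x,u,\nabla u)$ is the inverse metric of the graph, and $Q_0$ vanishes to second order in $(u,\nabla u)$. Both have derivatives bounded *uniformly on $\Sigma$*.

To see this, put $G=x+u$ and apply to $\partial_\tau G-a^{ij}\nabla_i\nabla_jG-G/2$ the projection $Z\mapsto Z^\perp-\nabla_{(1-A_u)^{-1}Z^T}u$, where $A_u$ is the shape operator. Its kernel is the tangent space of the graph. Apart from the drift in $L$, the unbounded field $x^T$ enters only through $A(x^T,\cdot)=2\nabla\mathbf H$, which is bounded with all derivatives.

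Regarding functions on $\Sigma$ as functions on $\Sigma_t$ turns $\partial_\tau-\mathcal L$ into $|t|(\partial_t-\Delta)$. Hence local parabolic estimates hold with uniform constants on unit parabolic neighborhoods that move along $x^T/2$. We always use them in this sense.

**Lemma 1.** If $N=n+1$, then $\Sigma$ has a tubular neighborhood of uniform width.

*Proof.* Fix a small $r_1$, and suppose $x+s\nu(x)\in\Sigma$ with $0<s\le r_1$. The local sheets through the two points are disjoint and have bounded curvature. So near $x$ the second sheet is the graph of a function $f>0$ with $|\nabla f|\le C\sqrt{r_1}$. By (2),
$$a^{ij}\nabla_i\nabla_jf-\tfrac12\nabla_{x^T}f+\tfrac14f-|\nabla f|\le0.$$

Suppose some such pair $(x,s)$ has $s<r_1$. Let $\phi=\rho^2-|x|^2$ and minimize $s/\phi(x)$ over all pairs with $|x|<\rho$. The minimum is attained because $\Sigma$ is properly embedded. For large $\rho$ it is less than $r_1/\rho^2$, so it occurs with $s<r_1$.

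At that point $\phi$ satisfies the same inequality as $f$. This gives $|x^T|^2-2|x^T|+\phi/4\le C$, hence $\rho^2\le C'$, which is false for large $\rho$. Thus no normal segment of length less than $r_1$ meets $\Sigma$ again. Nearby sheets are nearly parallel, so distinct local sheets are uniformly separated. ∎

Closed and asymptotically conical shrinkers have a uniform tubular neighborhood in any codimension. We therefore assume from now on that $\Sigma$ has one.

### Admissible flows

An integral Brakke flow is *unit-regular* if it is smooth near every spacetime point of Gaussian density one. We call it *admissible* if, in addition, it starts from a smooth closed embedded submanifold and agrees with the classical flow for a short time.

Such flows exist for all initial data, and they agree with the classical flow while the latter is smooth and embedded [I2, Wh, SW]. All our initial data have area ratios bounded by a constant depending only on $\Sigma$. We include this bound in the definition.

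We say that $\tilde M_\tau$ is *a graph in* $O\subset\mathbb R^N$ if the flow is smooth with multiplicity one near $O\times\{\tau\}$ and coincides there with the graph of a small normal field $u$ over $\Sigma$. The graph is allowed to miss $O$.

We use two known results, both valid in any codimension.

* *Pseudolocality* [INS, Theorem 1.5 and Remarks 1.6]. Suppose an admissible flow is, in a unit cylinder, a smooth graph with sufficiently small gradient. Then in a smaller cylinder, and for a definite time, it remains a smooth graph with small gradient.
* *Uniqueness* [CY]. Complete flows with bounded second fundamental form are determined by their initial data.

**Lemma 2.** Given $\eta,S>0$, there is $\delta_0>0$ with the following property, for every $x_0\in\mathbb R^N$. If an admissible flow is at time $\tau_0$ a graph in $B_{1/\delta_0}(x_0)$ with $[u]\le\delta_0$, then for $0\le s\le S$ it is at time $\tau_0+s$ a graph in $B_1(e^{s/2}x_0)$ with $[u]\le\eta$. The same holds for unrescaled flows over a static plane, with fixed center.

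*Proof.* Take counterexamples with $\delta_0\to0$. Undo the rescaling so that the initial time is $-1$, and translate $x_0$ to the origin. The translates of $\Sigma_t$ subconverge to a smooth, possibly empty flow $S_t$, with uniformly bounded geometry on the time interval in question.

By pseudolocality and sphere barriers, for a definite time the given flows are locally graphs with small gradient, on larger and larger balls. The $W^{2,1}_p$ and Schauder estimates bound these graphs in $C^{2,1/2}$ up to the initial time.

So the flows subconverge to a complete flow of bounded curvature starting from $S_{-1}$. By uniqueness this flow is $S_t$. Schauder estimates for (2) then give $[u]\to0$ locally. Finitely many repetitions cover the whole interval and give a contradiction. The planar case is identical. ∎

### The linear equation

**Lemma 3.** The operator $-L$ has discrete spectrum $\lambda_j\to\infty$, with an orthonormal basis of eigenfields $\psi_j$. Moreover:

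(a) For $s\ge1$, $\ |e^{sL}f|(x)\le C\|f\|\,e^{Ks}\exp\dfrac{|x|^2}{4(e^s+1)}$.

(b) $|\nabla^k\psi_j|\le C_{j,k}\langle x\rangle^{2\lambda_j+2K}$.

(c) Suppose $\kappa>0$ is not an eigenvalue. Put $q=2\kappa+4K$ and $\|f\|_*=\sup\langle x\rangle^{-q}|f|$. Let $\Pi$ be the orthogonal projection onto $V=\operatorname{span}\{\psi_j:\lambda_j<\kappa\}$. Then the $\|\cdot\|_*$-operator norm of $e^{T(L+\kappa)}(1-\Pi)$ tends to $0$ as $T\to\infty$.

*Proof.* Integrating $\mathcal L|x|^2=2n-|x|^2$ against $|f|^2e^{-|x|^2/4}$ gives $\||x|f\|^2\le4n\|f\|^2+16\|\nabla f\|^2$. With Rellich's theorem, this gives discreteness.

By Kato's inequality, $e^{-Ks}|e^{sL}f|$ is a subsolution of the heat equation on $\Sigma_t$, where $t=-e^{-s}$. The weighted monotonicity formula gives, first for $f\in C_c^\infty$ and then by density,
$$|e^{sL}f|(x)\le Ce^{Ks}\int_\Sigma|f(z)|\exp\Big(-\frac{|z-e^{-s/2}x|^2}{4(1-e^{-s})}\Big)dz\qquad(s\ge1).\tag{3}$$
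Cauchy–Schwarz and completing the square give (a).

Apply (a) to $\psi_j=e^{\lambda_js}e^{sL}\psi_j$ with $e^s=e\langle x\rangle^2$. This gives (b) for $k=0$, and local estimates give the rest.

For (c), let $\|f\|_*\le1$ and $f'=(1-\Pi)f$. By (b), $\|f'\|_*\le C$. Choose $\kappa'\in(\kappa,\kappa+1]$ with $\|e^{sL}f'\|\le Ce^{-\kappa's}$.

If $e\langle x\rangle^2\le e^T$, apply (a) to $e^{(T-s)L}f'$ with $e^s=e\langle x\rangle^2$. This gives $|e^{TL}f'|(x)\le Ce^{-\kappa'T}\langle x\rangle^q$. Otherwise (3) gives
$$|e^{TL}f'|(x)\le Ce^{KT}\langle e^{-T/2}x\rangle^q\le Ce^{-(\kappa+K)T}\langle x\rangle^q.\qquad∎$$

## 3. The local construction

Fix $\Lambda>0$ and a finite sum $\Psi=\sum a_je^{-\lambda_j\tau}\psi_j$ with all $\lambda_j\ge\Lambda$. Fix $\kappa\in(\Lambda,2\Lambda)$ that is not an eigenvalue, and $0<\gamma<\kappa/q$. Put
$$R=R(\tau)=e^{\gamma\tau},\qquad\varrho=e^{-\tau/2}\langle x\rangle,\qquad W=e^{-\kappa\tau}\langle x\rangle^q=\varrho^{2\kappa}\langle x\rangle^{4K}.$$
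For $|x|\le CR$ and $\tau\to\infty$, Lemma 3(b) gives
$$\varrho=o(1),\qquad W=o(1),\qquad|\nabla^k\Psi|^2\le C_k\varrho^{4\Lambda}\langle x\rangle^{4K}=o(W).\tag{4}$$
The same bound holds for each term of $\Psi$.

A flow is *controlled at time $\tau$* if $\tilde M_\tau$ is a graph in $B_{R(\tau)}$, with
$$u=\Psi+w,\qquad|w|\le W,\qquad[w]\le C_1W.$$
The constant $C_1\ge1$ is chosen below.

We define the low modes of $w$ so that they make sense for any measure. Let $\pi$ be the nearest point projection to $\Sigma$. Let $\omega_\tau$ be a continuous cutoff supported in the tubular neighborhood and in $B_{R/2}$, equal to $1$ on the half-width neighborhood inside $B_{R/4}$. For the rescaled measure $\tilde\mu_\tau$, set
$$\xi(\tau)=e^{\kappa\tau}\sum_{\lambda_j<\kappa}\psi_j\int\omega_\tau(x)\big\langle x-\pi x-\Psi(\pi x,\tau),\psi_j(\pi x)\big\rangle e^{-|\pi x|^2/4}\,d\tilde\mu_\tau\ \in V.$$
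This is continuous under weak convergence of $\tilde\mu_\tau$. For a graph with $[w]\le CW$ the Jacobian is $1+o(1)$, so
$$\xi(\tau)=e^{\kappa\tau}\,\Pi(w1_{B_{R/4}})+o(1).\tag{5}$$

Write $\mathsf S=e^{T(L+\kappa)}|_V$ and $\mathbb B=\{p\in V:\|p\|\le b\}$.

**Proposition 4.** There are $T$ and $C_1$, with $\|\mathsf S^{-1}\|\le\frac12$, such that the following holds for every small $b>0$ and all sufficiently large $\tau_0$. If an admissible flow is controlled at time $\tau_0$ and $\xi(\tau_0)\in\mathbb B$, then:

1. For $\tau_0\le\tau\le\tau_0+T$ it is a graph in $B_{R(\tau)/4}$, with $[w]\le CW$ and $|\partial_\tau w|\le C\langle x\rangle W$. Here $C$ is independent of $\tau_0$ and of the flow.
2. It is controlled at time $\tau_0+T$.
3. $\|\xi(\tau_0+T)-\mathsf S\xi(\tau_0)\|\le b/4$.

*Proof.* Write $s=\tau-\tau_0$ and $R_0=R(\tau_0)$. Here $o(1)$ refers to $\tau_0\to\infty$ with $T$ and $C_1$ fixed.

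*A barrier.* By (4) and Lemma 2, the flow is a graph with $[u]=o(1)$ on
$$\{|x|\le\tfrac12e^{s/2}R_0,\ 0\le s\le T\}.$$
Let $\Box=\partial_\tau-a^{ij}\nabla_i\nabla_j+\frac12\nabla_{x^T}$. By (2) and (4),
$$\big|\Box w-\tfrac12w-\langle w,A_{ij}\rangle A^{ij}\big|\le C(|w|^2+|\nabla w|^2)+o(W).$$
Absorbing the gradient term, we get $\Box|w|^2\le2K|w|^2+o(W^2)$.

Let $r=\langle e^{-s/2}x\rangle$. Since $x^\perp$ and $A$ are bounded, $|\Box r^2|\le Ce^{-s}$ and $|\nabla r|^2\le e^{-s}$. Hence both $F=r^{2q}$ and $F=e^r$ satisfy $\Box F\ge-C'e^{-s}F$, where $C'=C'(\Sigma,q)$. Also $W\le C_Te^{-\kappa\tau_0}r^q$. Therefore
$$e^{2Ks+C'(1-e^{-s})}\Big[(1+s/T)\,e^{-2\kappa\tau_0}r^{2q}+e^{r-R_0/2}\Big]$$
is a supersolution of the inequality for $|w|^2$. It dominates $|w|^2$ at $s=0$ and is at least $1$ on the lateral boundary. The maximum principle gives
$$|w|\le C_0\,e^{-\kappa\tau_0+Ks}\,r^q\qquad\text{for }|x|\le\tfrac13e^{s/2}R_0,\tag{6}$$
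with $C_0$ independent of $T$ and $C_1$.

*Choice of constants.* At $s=T$ and $|x|^2\ge e^T$, (6) gives $|w|\le C_02^{q/2}e^{-KT}W$. Fix $T$ so large that
$$C_02^{q/2}e^{-KT}\le1,\qquad e^{(1/2-\gamma)T}\ge5,\qquad\|\mathsf S^{-1}\|\le\tfrac12,$$
and the operator norm in Lemma 3(c) is at most $\frac14$. Take $b$ so small that $\|\mathsf Sp\|_*\le\frac14$ on $\mathbb B$.

We have
$$(\partial_\tau-L)w=\big(Q(\Psi+w)-Q(\Psi)\big)+Q(\Psi).$$
The bracket is a linear second-order expression in $w$ whose coefficients are $o(1)$ in the parabolic Hölder norm. In the same norm $Q(\Psi)=o(W)$.

Interior Schauder estimates and (6) therefore give $[w]\le C_1W$ in $B_{R(\tau_0+T)}$ at $s=T$. The constant does not involve the initial bound on $[w]$, and we take it as the definition of $C_1$. Schauder estimates up to the initial time give statement 1.

*The compact region.* It remains to prove statement 3, and $|w|\le W$ at $s=T$ for $|x|^2\le e^T$. Along any sequence of flows with $\tau_0\to\infty$, the fields $e^{\kappa\tau_0}w$ subconverge on $\Sigma\times[0,T]$ to a solution $f$ of $\partial_sf=Lf$ with $[f]\le C\langle x\rangle^q$.

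Thus $f(s)=e^{sL}f(0)$ and $\|f(0)\|_*\le1$. By (5), $\Pi f(0)\in\mathbb B$. It follows that $\|e^{\kappa T}f(T)\|_*\le\frac12$ and $e^{\kappa T}\Pi f(T)=\mathsf S\,\Pi f(0)$. Together with (5), this proves both claims for large $\tau_0$. ∎

### The initial family

Fix a linear right inverse $\iota:V\to C_c^\infty$ of $\Pi$, and take $b$ so small that $[\iota p]\le1$ on $\mathbb B$.

Let $\sigma$ be large. Suppose $\tilde M^0$ is a closed embedded submanifold that equals the graph of $\Psi(\cdot,\sigma)$ in $B_{R(\sigma)}$. Define $\tilde M^p$ by adding $e^{-\kappa\sigma}\iota p$ to this graph, and start the rescaled flow from it at time $\sigma$. Put
$$\xi_k=\xi(\sigma+kT),\qquad e_0=\xi_0-p,\qquad e_k=\xi_k-\mathsf S\xi_{k-1}.$$

The initial data are controlled, and $\|e_0\|\le b/4$ by (5). By induction, every admissible flow from $\tilde M^p$ has the following property:

$(*)$ If $\xi_j\in\mathbb B$ for all $j<k$, then $\|e_k\|\le b/4$, and the estimates of Proposition 4(1) hold on $[\sigma,\sigma+kT]$.

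In particular, if all $\xi_k\in\mathbb B$, then the flow realizes $\Sigma$ and $u=\Psi+O(e^{-\kappa\tau})$ on compact sets.

**Lemma 5.** Let $\xi_0,\dots,\xi_m:\mathbb B\to V$ be continuous, and define $e_k$ as above. Suppose $\|e_k(p)\|\le b/2$ whenever $\xi_j(p)\in\mathbb B$ for all $j<k$. Then some $p$ has $\xi_k(p)\in\mathbb B$ for all $k\le m$.

*Proof.* Let $\bar e_k$ be $e_k$ followed by the radial retraction onto $\frac12\mathbb B$. The map $p\mapsto-\sum_{k\le m}\mathsf S^{-k}\bar e_k(p)$ sends $\mathbb B$ to itself, so it has a fixed point by Brouwer's theorem.

At this point, if $e_j=\bar e_j$ for $j\le k$, then $\xi_k=-\sum_{k<j\le m}\mathsf S^{k-j}\bar e_j\in\mathbb B$. By induction the hypothesis gives $e_k=\bar e_k$ and $\xi_k\in\mathbb B$ for all $k\le m$. ∎

## 4. Proof of Theorem D

Take $\Psi=e^{-\lambda\tau}\psi$ and $\Lambda=\lambda$. Increase $\kappa$ if necessary so that Section 3 applies.

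To build $\tilde M^0$, cut off $\Psi(\cdot,\sigma)$ between radii $2R$ and $3R$. The resulting graph bounds a domain. Intersect this domain with a larger ball whose boundary is transverse to it, round the corner at a small scale, and take the boundary. The area ratios are bounded in terms of $\Sigma$. Put $M^p=e^{-\sigma/2}\tilde M^p$.

Brakke flows need not depend continuously on $p$, so we apply Lemma 5 to the Allen–Cahn equation
$$\partial_t\varphi=\Delta\varphi+2\epsilon^{-2}\varphi(1-\varphi^2),\qquad\varphi(\cdot,-e^{-\sigma})=\tanh(d_p/\epsilon).$$
Here $d_p$ is smooth, depends continuously on $p$, vanishes only on $M^p$, and has $|Dd_p|\le1$. It equals the signed distance near $M^p$ and $-|x|/2$ near infinity. For fixed $\epsilon$, the measures
$$\mu^{\epsilon,p}_t=\tfrac38\big(\epsilon|D\varphi|^2+\epsilon^{-1}(1-\varphi^2)^2\big)dx$$
depend continuously on $p$.

These initial data have nonpositive discrepancy, and their energies and density ratios are uniformly bounded. By [I1, To, TT], whenever $\epsilon_i\to0$ and $p_i\to p$, a subsequence of $\mu_t^{\epsilon_i,p_i}$ converges for every $t$ to an integral Brakke flow $\mu_t$ starting from $M^p$. The positive phases converge to sets $\Omega_t$ with $|D1_{\Omega_t}|\le\mu_t$. For almost every $t$, the multiplicity of $\mu_t$ is almost everywhere odd on $\partial^*\Omega_t$ and even elsewhere.

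**These limits are admissible.** The local energy inequality bounds $\iint\epsilon(\partial_t\varphi)^2$ by $Cr^n$ on parabolic balls of radius $r$. Cauchy–Schwarz applied to $(1-\varphi^2)\partial_t\varphi$ then gives the scale-invariant estimate
$$|(\Omega_t\triangle\Omega_s)\cap B_r(x)|\le Cr^n|t-s|^{1/2}\qquad(|t-s|\le r^2).$$

Consider a tangent flow at a point of density one. It is a multiplicity-one plane for negative times, and at most that plane afterwards. By Brakke's regularity theorem [Br, KT] and the parity statement, the blown-up phase is a half-space for negative times.

At all times the blown-up phase is constant on each side of the plane, and it is continuous in time. So it remains the same half-space. Hence the tangent flow is the static plane for all times, and Brakke's theorem shows that the point is regular.

Shortly after the initial time all densities are close to one, so the flow is smooth. Continuity of $\Omega_t$ prevents any component from vanishing. Thus it is the classical flow for a short time (see [SW, Appendix A] for initial regularity).

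**Conclusion.** Fix $m$. For small $\epsilon$, the maps $\xi_k(p)$ computed from $\mu^{\epsilon,p}$ satisfy the hypothesis of Lemma 5. Otherwise a limit flow would have, for some $k\le m$, $\xi_j\in\mathbb B$ for $j<k$ and $\|e_k\|\ge b/2$, contrary to $(*)$.

So there are $\epsilon_m\to0$ and $p_m$ with $\xi_k\in\mathbb B$ for $k\le m$. A subsequential limit is an admissible flow with all $\xi_k\in\mathbb B$. ∎

## 5. Eigenfunctions on a cylindrical end

Let $N=n+1$, and let $E$ be a cylindrical end with axis $v$ and cross-section $\Gamma$. Put $y=\langle x,v\rangle$, and identify normal fields with functions. We truncate $E$ to $\{y\ge y_0\}$ and increase $y_0$ when needed.

**Lemma 6.** There is a function $h>0$ on $E$ with $Lh=0$ and $|\nabla^kh|\le C_kh$. Moreover $h\asymp\hat h(y)$, where $\hat h$ is smooth, $y\hat h'/\hat h\ge1$, and $(y\partial_y)^k\log\hat h$ is bounded for each $k\ge1$.

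*Proof.* Let $\phi>0$ be the first eigenfunction of $\Gamma$, with $L_\Gamma\phi=\mu_\Gamma\phi$. Since $L_\Gamma H=H$, we have $\mu_\Gamma\ge1$. Extend $\phi$ smoothly to $\mathbb R^{n+1}$, independently of $y$.

On $E$ we have $\nabla_{x^T}\phi=D\phi\cdot(x-yv+2\mathbf H)$ and $\mathcal Ly=-y/2$. Hence
$$L(\phi y^m)=(\mu_\Gamma-m/2+o(1))\,\phi y^m\qquad(y\to\infty).$$
So $\phi y$ is a subsolution. With $m_0=2\mu_\Gamma+1$, both $\phi y^{m_0}$ and $\phi y^{m_0+1}$ are strict supersolutions.

Solving Dirichlet problems on an exhaustion gives a solution with $\phi y\le h\le C\phi y^{m_0}$. The supersolution $\phi y^{m_0+1}$ gives the comparison principle on each $\{y\ge s\}$ for functions that are $O(y^{m_0})$.

Let $h_-(s)$ and $h_+(s)$ be the minimum and maximum of $h/\phi$ on $\{y=s\}$. By comparison, $h_-(s)/s$ is nondecreasing and $h_+(s)/s^{m_0}$ is nonincreasing.

In time $\log4$, the flow of $x^T/2$ carries $\{y=s\}$ to within bounded distance of $\{y=2s\}$. The parabolic Harnack inequality therefore gives $h_+(s)\le Ch_-(2s)$. Hence $h_+\asymp h_-$ and $h_-(2s)\le Ch_-(s)$.

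Local estimates now bound $\nabla^kh$. Define $\log\hat h$ by mollifying $\log h_-$ in the variable $\log s$. ∎

For $f\in L^2$, regard $\Phi_f=e^{\tau L}f/h$ as a function on $E_t=\sqrt{-t}\,E$, $-1\le t<0$. On $E_t$, the letter $y$ denotes the unrescaled height. Then
$$\Box_h\Phi_f=0,\qquad\Box_h=\partial_t-\Delta-X\cdot\nabla,\qquad|X|\le C_h|t|^{-1/2}.\tag{7}$$
Since $(\partial_t-\Delta)y=0$, we have $|\Box_hy|\le C_h|t|^{-1/2}$, which is integrable in time.

**Lemma 7.** There is $\beta\in(0,1)$, depending only on $E$, such that every eigenfunction $L\psi=-\lambda\psi$ satisfies
$$\psi=h\,y^{2\lambda}\big(c_E(\psi)+O(y^{-\beta})\big)\quad\text{on }E$$
for some number $c_E(\psi)$.

*Proof.* The function $\psi/h$ lies in the kernel of $\mathcal L+2\nabla\log h\cdot\nabla+\lambda$. This operator sends $y^m$ to $(\lambda-m/2+O(1/y))y^m$. So, for large $m$, the functions
$$C(y^{2\lambda}-y^{2\lambda-1/2})+\epsilon y^m$$
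are positive strict supersolutions far out. By Lemma 3(b) they dominate $|\psi/h|$ at infinity. Comparing and letting $\epsilon\to0$ gives $|\psi/h|\le Cy^{2\lambda}$.

Thus, for small $r$, $\Phi_\psi$ is bounded on
$$\mathcal O_r=\{(x,t):x\in E_t,\ |y-1|\le r,\ -r^2\le t<0\}.$$

We claim that there are $\vartheta,c>0$, depending only on $E$, such that $\operatorname{osc}_{\mathcal O_{\vartheta r}}\Phi\le(1-c/2)\operatorname{osc}_{\mathcal O_r}\Phi$ for bounded solutions of (7).

Normalize so that $0\le\Phi\le1$. Replacing $\Phi$ by $1-\Phi$ if necessary, assume $\Phi\ge\frac12$ at a point with $y=1$ and $t=-r^2/2$. Harnack's inequality gives $\Phi\ge c=c(\vartheta)$ for $|y-1|\le r/2$ and $t=-\vartheta^2r^2$.

For a large $C'$ independent of $\vartheta$, the function
$$c\Big(1-\frac{4(y-1)^2}{r^2}-C'\,\frac{\vartheta r-\sqrt{-t}}{r}\Big)$$
is a subsolution on $\{|y-1|\le r/2,\ t\ge-\vartheta^2r^2\}$. It lies below $\Phi$ on the parabolic boundary. For small $\vartheta$ it is at least $c/2$ on $\mathcal O_{\vartheta r}$, which proves the claim.

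By iteration, $\Phi_\psi=c_E(\psi)+O(|t|^{\beta/2})$ at height $1$. This is the stated expansion. ∎

**Lemma 8.** For every $\varepsilon>0$ and all sufficiently large $\Lambda$, there is an eigenfunction $\psi$ with eigenvalue in $[\Lambda,(1+\varepsilon)\Lambda]$ and $c_E(\psi)\ne0$.

*Proof.* Let $c_j=c_E(\psi_j)$ and $Z(s)=\sum_jc_j^2s^{4\lambda_j}$. We first show that
$$\log Z(s)=\tfrac12s^2+o(s^2)\qquad(s\to\infty).\tag{8}$$
Put $y^\pm=y\pm2C_h(1-\sqrt{-t})$, so that $\pm\Box_hy^\pm\ge0$.

*Upper bound.* The function $(1-t)^{-1/2}e^{y^2/(4(1-t))}$ solves the one-dimensional heat equation, and it is convex and increasing for $y\ge0$. Since $|\nabla y|\le1$,
$$G=(1-t)^{-1/2}\exp\frac{(y^+)^2}{4(1-t)}$$
is a supersolution of (7).

Let $f$ be a finite combination of eigenfunctions with $\lambda_j\ge0$. By Lemma 3(a), $|\Phi_f|\le C\|f\|G$ at $t=-1/e$. The same holds on $\partial E_t$ afterwards, because $\|e^{\tau L}f\|\le\|f\|$. Since $\Phi_f$ grows polynomially, the maximum principle gives $|\Phi_f|\le C\|f\|G$ for $-1/e\le t<0$.

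This bound extends to the closed span by density. The finitely many negative modes are covered by Lemma 7. So for every $f\in L^2$ the limit
$$\ell_s(f)=\lim_{t\to0}\Phi_f\big|_{y=s}$$
exists and defines a bounded functional, with $\|\ell_s\|\le e^{s^2/4+O(s)}$. As $\ell_s(\psi_j)=c_js^{2\lambda_j}$, we have $Z(s)=\|\ell_s\|^2$. This gives the upper bound.

*Lower bound.* Put $a=s/2$. Let $f\ge0$ be $he^{ay}$ times a fixed cutoff that is supported in $E$ and equals $1$ for $y\ge y_0+1$. Then $\|f\|^2\le e^{s^2+o(s^2)}$ and $\Phi_f\ge0$.

Given $\epsilon\in(0,1)$, choose $y_1>y_0+1$ so that $|\nabla y|^2\ge1-\epsilon$ on $E\cap\{y\ge y_1\}$. On $E_t\cap\{y\ge y_1\sqrt{-t}\}$, the function
$$\exp\big(ay^-+(1-\epsilon)a^2(1+t)\big)-\exp(ay_1+a^2)$$
is a subsolution. It lies below $\Phi_f$ on the parabolic boundary and is $o(G)$ at infinity. Hence it lies below $\Phi_f$ everywhere, and
$$\ell_s(f)\ge e^{(3-\epsilon)s^2/4-O(s)}.$$
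Now $Z(s)\ge\ell_s(f)^2/\|f\|^2$, and $\epsilon$ is arbitrary. This proves (8).

*No gaps.* For $\alpha>1$, consider the terms of $Z(s)$ with $\lambda_j\ge\alpha s^2/4$. For $0<\alpha<1$, consider those with $\lambda_j\le\alpha s^2/4$. In either case their sum is at most
$$\alpha^{-\alpha s^2/2}Z(\sqrt\alpha\,s)=\exp\big((\alpha-\alpha\log\alpha+o(1))s^2/2\big)=o(Z(s)),$$
since $\alpha-\alpha\log\alpha<1$ for $\alpha\ne1$. So for large $s$ there is a $j$ with $c_j\ne0$ and $4\lambda_j/s^2$ as close to $1$ as we wish. Take $s^2=4(1+\varepsilon/2)\Lambda$. ∎

## 6. Realization at the first singular time

We prove Theorems A and C together. If there are no cylindrical ends, take $\Psi=e^{-\lambda\tau}\psi$ as in Section 4 and skip everything that concerns such ends.

In Theorem A, distinct ends have no asymptotic direction $v$ in common. Indeed, the translates $E-\rho v$ converge to $S\times\mathbb Rv$, where $S\subset v^\perp$ is a linear hyperplane or a closed shrinker. Any two such $S$ intersect, by the avoidance principle when one is closed. A common direction would therefore contradict Lemma 1.

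In this section $C$, $c$ and the constants in $\asymp$ depend only on $\Sigma$. We choose, in this order, a small $\eta$, a small $\delta$, a large $\Lambda$, and a large $\sigma$. Terms $o(1)$ tend to zero as $\sigma\to\infty$, uniformly for $\tau\ge\sigma$.

### 6.1 The choice of $\Psi$

Let $\beta$ be as in Lemma 7 for all cylindrical ends. Put $P=8K+2$ and $\varepsilon=\beta/(2P)$.

For each distinct eigenvalue $\lambda\in[\Lambda,(1+\varepsilon)\Lambda]$, choose an eigenfunction $\psi^\lambda$ outside the kernels of all those $c_E$ that are nonzero on its eigenspace. Set
$$\Psi=\sum_\lambda e^{-\lambda\tau}\psi^\lambda,\qquad\tfrac32\Lambda<\kappa<2\Lambda,\qquad\gamma=\frac{\Lambda}{2\Lambda+P}<\frac\kappa q,$$
with $\kappa$ not an eigenvalue.

Fix a cylindrical end $E$. By Lemma 8 there is a smallest $\lambda$ in the window with $c_E(\psi^\lambda)\ne0$. Orient the normal $\nu$ of $E$ so that this coefficient is positive, and put
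$$\Theta=e^{-\lambda\tau}\psi^\lambda,\qquad\theta=c_E(\psi^\lambda)\,e^{-\lambda\tau}y^{2\lambda}\hat h(y).$$
The function $\theta$ is increasing in $y$. For $y\ge R/16$ and $k\ge1$, Lemmas 6 and 7 and local estimates give
$$\Theta\asymp\theta,\quad|\nabla^k\Theta|\le C_k\theta,\quad|\nabla^k\log\theta|=o(1),\quad\tfrac12-o(1)\le\big(\partial_\tau+\tfrac12\nabla_{x^T}\big)\log\theta\le C.$$
The constants are independent of $\lambda$, because $e^{-\lambda\tau}y^{2\lambda}$ varies by a factor $1+o(1)$ on moving unit parabolic neighborhoods.

Since $(\partial_\tau-L)\Theta=0$, for each fixed $m>0$ and large $\sigma$ we get
$$(\partial_\tau-L)(\Theta\theta^m)\ge\tfrac m3\,\Theta\theta^m,\qquad[\Theta\theta^m]\le C\theta^{m+1}.\tag{9}$$

Now consider $R/16\le y\le4R$. There $\theta=o(1)$ by (4). Up to factors independent of $\tau$, we have $\varrho^{2\Lambda}=R^{-P}$, and hence
$$\theta\ge R^{-P-\beta/2}\hat h(R)\ge R^{1-P-\beta/2},\qquad RW\le R^{-P}.$$
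By Lemma 7, the terms of $\Psi$ with eigenvalue below $\lambda$ are $O(R^{-P-\beta}\hat h(R))=o(\theta)$. Those with eigenvalue above $\lambda$ are $o(\theta)$ because $\varrho=o(1)$. The same bounds hold for their derivatives.

So whenever the estimates of Proposition 4(1) hold,
$$[u-\Theta]=o(\theta),\qquad-\partial_\tau u=\lambda\Theta+o(\theta)\qquad\text{for }R/10\le y\le R/5.\tag{10}$$

### 6.2 The initial submanifold

Here $\tau=\sigma$. Fix a cutoff $\chi$ equal to $1$ on $(-\infty,2]$ and to $0$ on $[3,\infty)$.

*Cylindrical ends.* Let $\Omega\subset v^\perp$ be the side of $\Gamma$ into which $\nu$ points, and let $d=\operatorname{dist}(\cdot,\Gamma)$. Fix a smooth, $C^3$-small function $\zeta$ on $(-\infty,5]$, with $\zeta=0$ on $(-\infty,0]$ and $\zeta'>0$ on $(0,5]$.

Fix a smooth function $F$ on $\Omega$ that is a nondecreasing function of $d$. We require that $F=\zeta^{-1}(d)$ for $d\le\zeta(4)$, and that $F$ is constant outside a small neighborhood of $\Gamma$. These choices depend only on $\Gamma$ and the side $\Omega$.

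Define $Y>4R$ by $\theta(Y,\sigma)=4\delta$. Over $E\cap\{y\le Y+4\}$ take the graph of
$$u=\chi(y-Y)\,\Theta+\chi(y/R)(\Psi-\Theta)+\zeta(y-Y).$$
For $Y+3\le y\le Y+4$, this graph is $o(1)$-close to the *cap*
$$\{z+(Y+F(z))v:z\in\Omega\}.$$
Interpolate there and continue along the cap. If $\Omega$ is bounded, this closes the end.

If $\Omega$ is unbounded, the cap is a hyperplane outside a compact set. Fix a smooth closed convex hypersurface in $\{y\ge0\}$ that contains the unit disc of $v^\perp$. Dilate it by $\sqrt Y$, translate it along $v$ so that its flat face lies in that hyperplane, and use it to close the end. The sphere $\{|x-yv|=Y^{1/4}\}$ in the flat face is called the *rim*.

*Conical part.* Take the graph of $\chi(|x|/R)\Psi$. At a radius $R'$ much larger than $R$ and all the $Y$, interpolate from $\Sigma$ to its cone. Then attach $R'\mathcal S$, where $\mathcal S\subset\mathbb R^N\setminus B_1$ is a fixed compact embedded submanifold that is bounded by the link and is conical near it.

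Such an $\mathcal S$ exists. Truncate $\Sigma$, close any cylindrical ends, make it conical near its boundary, move it off the origin, rescale, and invert in the sphere.

This defines a closed embedded $\tilde M^0$ whose area ratios are bounded in terms of $\Sigma$ alone. Near points of the conical part outside $B_{R/6}$, and near points on or beyond a rim, it is $o(1)$-close to a single plane on balls of any fixed radius.

### 6.3 A Jacobi field

On the part of the flow that comes from $E$, let $\nu_M$ be the unit normal continuing $\nu$, and write $\mathbf H=-H\nu_M$. Both $H$ and
$$J=-\langle x,\nu_M\rangle-2tH$$
solve $(\partial_t-\Delta-|A|^2)f=0$ on $M_t$, and $|A|$ is a subsolution where it is nonzero.

At graphical points put $U=-\partial_\tau u=-Lu-Q(u)$. Then $J=2\sqrt{-t}\,\langle\nu,\nu_M\rangle\,U$. For a small graph, the inequality
$$J>4|t||H|\tag{11}$$
therefore holds as soon as $U$ exceeds a constant depending only on $\Sigma$.

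At the initial time there are three regions.

* For $R/8\le y\le Y$, we have $U=\lambda\Theta+o(\theta)+O(\theta^2)\ge\frac34\lambda\Theta$.
* For $Y\le y\le Y+1$, we have $-L\big(\zeta(y-Y)\big)=\frac12y\zeta'+O(1)\ge-C$. Hence $U\ge c\lambda\delta-C$.
* From $y=Y+1$ on, up to the rim if there is one, the rescaled curvature is bounded, and $\langle\nu_M,v\rangle\le-c$ for small $\delta$. Hence $J/\sqrt{-t}\ge cY-C$.

We take $\Lambda\delta$ large. Then initially $J>0$ from $y=R/8$ on, and (11) holds from $\theta=\delta/4$ on. Both statements hold up to the rim if there is one.

### 6.4 No earlier singularities

**Proposition 9.** For large $\sigma$, the following holds for all $p\in\mathbb B$ and all $k$. If an admissible flow from $\tilde M^p$ has $\xi_j\in\mathbb B$ for all $j<k$, then it is smooth and embedded on $[\sigma,\sigma+kT]$.

*Proof.* Suppose this first fails at $\tau^*\le\sigma+kT$, and let $t^*=-e^{-\tau^*}<0$. By $(*)$, Proposition 4(1) and (10) hold up to $\tau^*$. We work on $[\sigma,\tau^*)$. Steps 1–3 concern a fixed cylindrical end.

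**Step 1. The end is a graph up to amplitude $\delta$.** Let
$$\mathcal T_a(\tau)=\{x\in\mathbb R^{n+1}:y\ge R/8,\ \theta\le a,\ |x-yv|\le\sqrt y\}.$$
We claim that $\tilde M_\tau$ is a graph in $\mathcal T_\delta$ with $[u]\le C_2\theta$, where $C_2=C_2(\Sigma)$. This holds initially. Assume it holds up to time $\tau_1$, and let $\tau\le\tau_1+2$.

For $x\in\mathcal T_{2\delta}(\tau)$, put $\tau'=\max(\sigma,\tau-2)$ and $x'=e^{(\tau'-\tau)/2}x$. If $\tau'=\tau-2$, then $\theta(x',\tau')\le2\delta/e$, because $y\hat h'/\hat h\ge1$. So for large $\sigma$, a ball of any fixed radius about $x'$ lies in $\mathcal T_\delta(\tau')\cup B_{R(\tau')/4}$. If $\tau'=\sigma$, then $\theta(x',\sigma)\le2\delta$, and we use the explicit initial data.

In both cases the flow is a graph in that ball at time $\tau'$, with $[u]\le C\delta$. For small $\delta$, Lemma 2 shows that the flow is a graph in $\mathcal T_{2\delta}$ with $[u]\le\eta$ up to time $\tau_1+2$.

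To improve this bound, choose $C_3$ with $C_3\Theta\ge\theta$, and $m\ge1$ with $C_3\eta(3/4)^m\le2\delta$. Set
$$\bar u=\Theta(2+\theta^{1/2})+z,\qquad z=C_3\eta\,\frac{\Theta\theta^m}{(2\delta)^{m+1}}.$$
On $\mathcal T_{2\delta}$ we have $z\le C\eta$, and (9) gives
$$(\partial_\tau-L)\bar u\ge c(\theta^{3/2}+z),\qquad|Q(\pm\bar u)|\le C(\theta^2+\eta z).$$
So for small $\eta$ and $\delta$, the functions $\bar u$ and $-\bar u$ are a strict supersolution and a strict subsolution of (2).

We have $|u|<\bar u$ initially. The same holds at $y=R/8$ by (10), and at $\theta=2\delta$ because $z\ge\eta$ there. Hence $|u|\le\bar u$, and in particular $|u|\le4\Theta$ on $\mathcal T_{3\delta/2}$.

Schauder estimates, together with (10) near $y=R/8$, give $[u]\le C_2\theta$ on $\mathcal T_\delta$. The constant depends only on $\Sigma$, which closes the induction.

**Step 2. The speed is large at amplitude $\delta/4$.** Cut $M_t$ along the graph over $E\cap\{y=R/8\}$, and let $\mathcal D_t$ be the part beyond the cut.

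If there is a rim, Lemma 2 shows that near it the flow stays $o(1)$-close to a static plane, at scale $e^{-\sigma/2}$, until time $0$. In that case we cut also along the rim, kept at a fixed unrescaled distance from the axis, and remove from $\mathcal D_t$ what lies beyond. On the rim $J\ge\frac12e^{-\sigma/2}Y$, and (11) holds.

The sets $\mathcal D_t$ are smoothly varying compact domains. By §6.3 and (10), $J>0$ on their parabolic boundary. So $J>0$ on $\mathcal D_t$, and therefore $U>0$ on $\mathcal T_\delta$.

Differentiating (2) in $\tau$ gives $(\partial_\tau-L-Q'(u))U=0$. By Step 1, $|Q'(u)f|\le C\theta[f]$. Put
$$\underline U=\lambda\Theta\big(\tfrac34-(\theta/\delta)^{1/2}\big).$$
For small $\delta$, (9) gives on $\mathcal T_\delta$
$$(\partial_\tau-L-Q'(u))\underline U\le\lambda\big(-c\,\delta^{-1/2}\theta^{3/2}+C\theta^2\big)<0.$$

We have $U\ge\underline U$ initially and at $y=R/8$. The same holds at $\theta=\delta$, where $\underline U<0<U$. Hence $U\ge\underline U$ throughout.

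At $\theta=\delta/4$ this gives $U\ge c\lambda\delta$. Since $\Lambda\delta$ is large, (11) holds there at all times.

**Step 3. The rest of the end has bounded curvature.** Let $\mathcal D'_t$ be the part of $\mathcal D_t$ beyond the graph over $\{\theta=\delta/4\}$. We have shown that (11) holds on its parabolic boundary.

Fix $t_1<t^*$. For $t\le t_1$ we have $|t|\ge|t_1|$. So the Jacobi fields $J\pm4|t_1|H$ are positive on the parabolic boundary up to time $t_1$, and hence inside. Evaluating at $t=t_1$ shows that (11) holds on all of $\mathcal D'_t$.

Consequently
$$J\le|x|+2|t||H|\le|x|+J/2,\qquad\text{so}\qquad J\le2|x|.$$

On the parabolic boundary, $|A|$ is bounded above and $J$ is bounded away from zero, uniformly for $t<t^*$. The maximum principle then bounds $|A|/J$ on $\mathcal D'_t$. With Step 1, $|A|$ stays bounded on $\mathcal D_t$ as $t\to t^*$.

**Step 4. The remaining part.** Let $\mathcal Z_t$ be the closure of the complement of all the $\mathcal D_t$ in $M_t$, and let $x\in\mathcal Z_t$. If $e^{\tau/2}|x|\le R(\tau)/5$, then Proposition 4(1) gives $|A|\le C|t|^{-1/2}$ at $x$.

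Otherwise, let $\tau'\in[\sigma,\tau]$ be the first time at which $x'=e^{\tau'/2}x$ satisfies $|x'|\ge R(\tau')/5$. Since $e^{-\tau/2}R(\tau)$ decreases, from time $\tau'$ on the cuts $\{y=R/8\}$ stay at unrescaled distance at least $c\,e^{-\tau'/2}R(\tau')$ from $x$. The rims are almost stationary.

Comparison with a sphere shrinking to $(x,t)$ therefore shows that $x'$ lies within bounded distance of the rescaled set $\mathcal Z$ at time $\tau'$. So $x'$ is near the conical part, or near a point on or beyond a rim.

By §6.2 or Proposition 4(1), $\tilde M_{\tau'}$ is then $o(1)$-close to a single plane on a ball of any fixed radius about $x'$. By Lemma 2, the flow is a single smooth sheet in $B_{e^{-\tau'/2}}(x)$ until time $0$, with
$$|A|\le e^{\tau'/2}\le|t|^{-1/2}.\tag{12}$$

Thus the curvature stays bounded, and the classical flow extends past $t^*$. It remains embedded. For hypersurfaces this follows from the maximum principle. In higher codimension $\mathcal Z_t=M_t$, and we have just shown that the flow is locally a single sheet through time $t^*$. This contradicts the choice of $\tau^*$. ∎

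### 6.5 Proof of Theorems A and C

Let $\mathcal G_{-1}=\mathbb B$ and $\mathcal G_k=\{p\in\mathcal G_{k-1}:\xi_k(p)\in\mathbb B\}$.

By Proposition 9, for $p\in\mathcal G_{k-1}$ the flow is classical on $[\sigma,\sigma+kT]$. So $\xi_k$ is well defined and continuous on $\mathcal G_{k-1}$, and by induction each $\mathcal G_k$ is compact.

Extend each $\xi_k$ continuously to $\mathbb B$ by Tietze's theorem. By $(*)$ and Lemma 5, every $\mathcal G_k$ is nonempty. For $p\in\bigcap_k\mathcal G_k$, the flow is smooth, closed and embedded on $[-e^{-\sigma},0)$. It realizes $\Sigma$, with $u=\Psi+O(e^{-\kappa\tau})$ on compact sets.

Since $\Sigma$ is nonflat, $0$ is the first singular time. This proves Theorem A.

If there are no cylindrical ends, Step 4 covers all of $M_t$ and gives the type I bound. For $x$ away from the origin the time $\tau'$ is bounded, so (12) shows that the origin is the only singular point. This proves Theorem C. ∎

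### 6.6 Proof of Corollary B

L. Wang [Wa] proved that each end of a shrinker of finite topology in $\mathbb R^3$ is smoothly asymptotic to a regular cone or to a round cylinder. In particular the curvature is bounded, and Lemma 1 shows that the convergence has multiplicity one. So Theorem A realizes every nonflat shrinker of finite topology.

Conversely, Bamler and Kleiner [BK, §1.2] proved that every tangent flow of a closed embedded surface flow at its first singular time is a smooth embedded shrinker of multiplicity one. They also proved that it has finitely many ends, each conical or cylindrical, so it has finite topology. At a singular point it is nonflat, by the local regularity theorem [Wh]. ∎
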